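# Consecutive Ones via Slack-Preserving Rounding: A Constant-Factor Approximation for the Number of Gaps

Claude

*Autonomous unpublished manuscript*

## Abstract

Ordering the columns of a binary matrix so that the ones in each row have few gaps is a classical NP-hard problem. Its known approximation algorithms count blocks of ones, so their guarantees allow many gaps even when very few are needed. We give the first constant-factor approximation for the number of gaps. If a matrix with $m$ nonzero rows can be ordered with $m+q$ blocks, our algorithm finds an order with $m+O(q)$ blocks in expected polynomial time. This follows from a new rounding theorem for the subtour relaxation of the traveling salesman problem: every feasible point $x$ can be rounded to a random tour that crosses each cut $\delta(S)$ at most $2+O(x(\delta(S))-2)$ times in expectation.

## 1 Introduction

A binary matrix has the *consecutive ones property* if its columns can be ordered so that the ones in every row form a single block. Booth and Lueker (1976) showed how to test this in linear time. When the property fails, a natural goal is to minimize the number of *gaps*, that is, maximal runs of zeros lying between two ones of a row. This problem is NP-hard (Kou, 1977). It arises in the physical mapping of DNA, where gaps record experimental errors (Alizadeh et al., 1995; Greenberg and Istrail, 1995), and in set visualization, where they are breaks in the lines of a diagram (Dobler and Nöllenburg, 2022). Throughout, $m$ is the number of nonzero rows and $q$ is the minimum number of gaps.

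*Traveling salesman algorithms.* After a zero column is added, the Hamming length of a tour of the columns is twice the number of blocks. Christofides' algorithm therefore gives a $3/2$-approximation for the number of blocks (Haddadi and Layouni, 2008). Improvements for metric TSP, beginning with Karlin et al. (2021), carry over. However, a ratio $\alpha>1$ for blocks only promises $(\alpha-1)m+\alpha q$ gaps. This says little when the data are nearly consistent and $q$ is much smaller than $m$.

*Additive approximation.* Awasthi et al. (2012) studied the same issue for phylogenies, where binary strings are connected by a Steiner tree instead of a tour. For $m$ characters and optimum $m+q$, they found a tree of length $m+O(q^2)$ and asked whether $m+O(q)$ is achievable. For orderings, we know of no earlier polynomial-time algorithm that approximates $q$ within a constant or polylogarithmic factor.

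**The present work: approximating gaps by preserving the slack of every cut.** We show that the number of gaps can be approximated within a constant factor. In the subtour relaxation, the *slack* of a cut measures how far its value lies above two, and it acts as a fractional number of gaps. Our rounding turns slack into gaps at a constant rate, for all cuts at once. We obtain:

- a polynomial-time rounding of any subtour solution in which the expected number of gaps of every set is at most a constant times its slack (Theorem 3.1);
- a constant-factor approximation for the weighted number of gaps, even if specified rows are required to have no gaps (Corollary 4.1);
- the same guarantee for circular orders, and for the amount by which an $\ell_1$ tour exceeds the bounding-box lower bound (Corollary 4.2).

A constant factor is the best kind of guarantee one can expect. An approximation scheme for gaps would give one for blocks, and hence for Hamming TSP, which is APX-hard (Trevisan, 2000). Our constant is very large, and we have not tried to optimize it.

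## 2 Preliminaries and Related Work

For a vertex set $S$, let $E(S)$ be the pairs inside $S$, and let $\delta(S)$ be the pairs with exactly one end in $S$. The latter pairs *cross* $S$. For a vector $c$ on pairs, $c(A,B)$ is the total weight between disjoint sets $A$ and $B$. A set $X$ *splits* $U$ if both $U\cap X$ and $U\setminus X$ are nonempty.

### 2.1 Gaps and the Subtour Relaxation

Let $V$ consist of the columns and an extra *root* $r$. A nonzero row is a nonempty set $S\subseteq V\setminus\{r\}$. A column order is a tour $H$ of $V$, read starting after $r$. If $\delta_H(S)$ denotes the tour edges crossing $S$, then the row has
$$\operatorname{gap}_H(S)=\tfrac12|\delta_H(S)|-1$$
gaps. The subtour polytope is
$$\mathcal P(V)=\{x\ge0:\ x(\delta(v))=2\ \text{ for } v\in V,\quad x(\delta(S))\ge2\ \text{ for }\emptyset\ne S\subsetneq V\}.$$
For $x\in\mathcal P(V)$, the *slack* of $S$ is
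$$\sigma(S)=\tfrac12x(\delta(S))-1=|S|-1-x(E(S))\ge0 .$$
For disjoint nonempty sets $A,B$ with $A\cup B\neq V$, we have
$$x(A,B)=\tfrac12\big(x(\delta(A))+x(\delta(B))-x(\delta(A\cup B))\big)\ \ge\ 2-\tfrac12x(\delta(A\cup B)).\tag{1}$$

### 2.2 Standard Tools

**Splitting off.** Let $x\in\mathcal P(V)$ with $Nx$ integral, and let $D\subseteq V$ with $|V\setminus D|\ge2$. In polynomial time one can find $x'\in\mathcal P(V\setminus D)$, with $Nx'$ integral, such that
$$x'_e\ge x_e\ \text{ for } e\in E(V\setminus D),\qquad x'(\delta(S\setminus D))\le x(\delta(S))\ \text{ for all }S\subseteq V.\tag{2}$$
This is Lovász's (1979) splitting-off theorem, applied one vertex at a time to the $2N$-regular, $2N$-edge-connected multigraph $Nx$. Frank (1992) gives a polynomial algorithm for capacities in binary.

**Forests and trees.** A vector $y\ge0$ with $y(E(U))\le|U|-1$ for all nonempty $U$ is a convex combination of forests (Edmonds, 1971). A nonnegative vector whose cuts all have value at least two dominates a convex combination of spanning trees (Nash-Williams, 1961; Tutte, 1961). Both combinations can be computed in polynomial time (Grötschel et al., 1988). Pairwise intersecting subtrees of a forest have a common vertex, and the intersection graph of subtrees is chordal (Gavril, 1974).

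**Small cuts.** The cuts within a fixed factor of the minimum cut can be listed in polynomial time (Nagamochi et al., 1997).

### 2.3 Near-Minimum Cuts and Ordering Connections

By the cactus representation of minimum cuts (Dinitz et al., 1976), some order makes all sets of zero slack consecutive. This fails for any positive tolerance. For example, put weight $1-1/n$ on the edges of an $n$-cycle, and join each of its vertices to $r$ with weight $2/n$. Each adjacent pair has slack $1/n$, but every order separates one such pair.

The polygon representation of Benczúr (1995) and Benczúr and Goemans (2008) describes these obstructions. We use one of its elementary ingredients, the absence of 3-cycles of near-minimum cuts, and reprove it in Lemma 3.2. We also use an observation from randomized TSP rounding (Oveis Gharan et al., 2011; Karlin et al., 2021): a set is disconnected in a random tree with probability at most its slack. The chains in Lemma 3.3 resemble the narrow cuts of An et al. (2015).

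Recently, Klein et al. (2026) constructed spanning trees that cross every near-minimum cut a bounded number of times. Our task requires a tour that crosses such a cut *exactly twice*, except with probability proportional to its slack. The same tour must also control all other cuts.

## 3 Slack-Preserving Rounding Algorithm

**Theorem 3.1.** *There is a randomized polynomial-time algorithm that, given a rational $x\in\mathcal P(V)$, returns a tour $H$ such that*
$$\mathbb E[\operatorname{gap}_H(S)]\le10^9\,\sigma(S)\qquad\text{for every nonempty }S\subseteq V\setminus\{r\}.$$

The algorithm has two phases. The first joins paths until every set of small slack is connected, and sets aside any paths that do not fit. The second inserts those paths at places where the relaxation has slack. The supporting results are proved in the appendix.

### 3.1 Protected Sets and Fixed Edges

Let $\varepsilon=10^{-4}$. A set is *protected* if it is a nonempty intersection of one or more subsets of $V\setminus\{r\}$, each of slack at most $\varepsilon/2$.

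**Lemma 3.2.** *Every protected set is an intersection of at most two such subsets, and has slack at most $\varepsilon$.*

The protected sets can therefore be listed in polynomial time.

At time $t$, the algorithm holds a vertex set $V_t\ni r$, a point $x_t\in\mathcal P(V_t)$ with slack function $\sigma_t$, and a graph $F_t$ of *fixed edges* on $V_t\setminus\{r\}$. The components of $F_t$ are paths (possibly single vertices) and cycles. Initially $V_0=V$, $x_0=x$, and $F_0$ has no edges.

For protected $S$, write $S_t=S\cap V_t$. We call $S_t$ *active* if $F_t[S_t]$ has at least two components. The vector $x_t$ changes only by splitting off, so (2) gives $x_t(\delta(S_t))\le2+2\varepsilon$.

Each step $s$ produces a fixed path $R_s$, which we identify with its vertex set. A pair in $V_t$ is *covered* at time $t$ if it lies inside $R_s$ for some $s<t$. Define
$$w_t(e)=\begin{cases}1-\varepsilon& e\text{ is a fixed edge},\\ 0& e\text{ is covered but not fixed},\\ x_t(e)& e\text{ is not covered}.\end{cases}$$
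Every fixed edge will be covered. We maintain two invariants.

- **(I1)** For $s<t$, the set $R_s\cap V_t$ is empty or induces a path in $F_t$. Every active set meets this path in a prefix or a suffix, possibly empty or complete.
- **(I2)** Every active set $A$ satisfies $w_t(\delta(A))\le2+2\varepsilon$.

### 3.2 Joining Paths

Let $Q$ be an inclusion-minimal active set, and write $\bar Q=V_t\setminus Q$. A *bottleneck* is a partition of $Q$ into nonempty sides $Y,Y'$ such that, for both $c=x_t$ and $c=w_t$,
$$c(Y,Y')\le1.1,\qquad c(Y,\bar Q)\ge0.9,\qquad c(Y',\bar Q)\ge0.9.$$
A set $X\subseteq V_t\setminus\{r\}$ is *aligned* if $X\cap Q$ is empty, equals $Q$, or is a side of a bottleneck.

**Lemma 3.3.** *Suppose that (I1) and (I2) hold.*

*(a) $Q$ has a partition into nonempty* cells *$B_1,\dots,B_k$ such that the bottlenecks are exactly the partitions $(B_1\cup\dots\cup B_i,\ B_{i+1}\cup\dots\cup B_k)$ for $1\le i<k$.*

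*(b) A union $U$ of consecutive cells satisfies $c(\delta(U))\le2.4+2\varepsilon$ for $c\in\{x_t,w_t\}$. Every partition of $U$ into two nonempty parts has $x_t$-weight at least $2/3$ between the parts.*

*(c) A fixed edge between different cells joins consecutive cells, and each consecutive pair has at most one such edge. At most two fixed edges leave $Q$. If $k\ge2$, at most one leaves from $B_1$, at most one from $B_k$, and none from the other cells.*

*(d) Every active set is aligned.*

The *entry edge* of $B_i$ is its fixed edge to $B_{i-1}$, or to $\bar Q$ when $i=1$. Its *exit edge* is its fixed edge to $B_{i+1}$, or to $\bar Q$ when $i=k$. Either may be absent. If $k=1$, the fixed edges leaving $Q$ receive distinct roles arbitrarily. By (c), each fixed cycle contained in $Q$ lies in a single cell.

To *retire* a path or cycle means to store it for the second phase and remove its edges from the fixed graph.

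> **Algorithm 1: JoinPaths.** While an active set exists, perform step $t$ as follows.
>
> 1. Choose an inclusion-minimal active set $Q$ and compute its cells.
> 2. In each cell $B_i$, sample a spanning tree $T_i$ with $\Pr[e\in T_i]\le3x_t(e)$.
> 3. Retire each fixed cycle contained in $Q$. Keep one of its vertices as an isolated *representative*, and discard the others.
> 4. The fixed edges now divide each cell into paths, called *pieces*. Direct the pieces so that an entry edge meets the start of its piece and an exit edge meets the end of its piece. List the pieces of $B_i$ in the order in which their starts occur in a depth-first preorder of $T_i$.
>    - If one piece meets both the entry and the exit edge, call it the *host*. Concatenate the other pieces, if any, into one path, called the *guest*. Retire the guest and discard its vertices.
>    - Otherwise, move the piece with the entry edge to the front and the piece with the exit edge to the back, when they exist. Concatenate all pieces using new fixed edges.
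> 5. Each cell now holds one path. Add the missing fixed edges that join these paths, in cell order, into a path $R_t$.
> 6. Let $D_t$ be the set of discarded vertices. Set $V_{t+1}=V_t\setminus D_t$, and obtain $x_{t+1}$ by splitting off $D_t$.

The cells can be computed by listing small cuts, since each side of a bottleneck has cut value below three. The trees exist by Lemma 3.3(b).

For a guest $Z$ created at step $t$ with host $h$, let $\mu_Z$ be the restriction of $x_{t+1}-x_t$ to $E(h)$. Write $|\mu_Z|$ for its total weight. This vector will determine where $Z$ is reinserted.

**Lemma 3.4.** *Suppose that (I1) and (I2) hold at time $t$.*

*(a) If $X$ is aligned, then $w_{t+1}(\delta(X\setminus D_t))\le w_t(\delta(X))$.*

*(b) Every guest of step $t$ satisfies $|\mu_Z|\ge1/2$.*

*(c) Inactive sets remain inactive, and (I1) and (I2) hold at time $t+1$.*

Each step makes $Q$ inactive, so Algorithm 1 stops at a polynomially bounded time $T$. The set $V\setminus\{r\}$ has slack zero and is protected. Hence $F_T$ is a single path or cycle, which we retire at time $T$.

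### 3.3 Assembling the Tour

Suppose that $A$ is nonempty and connected in $F_t$. Its *home* is the first path or cycle retired from time $t$ onward that meets $A$. Within a step, cycles are retired before guests. Only whole components are retired, so the home contains $A$, and $A$ loses no vertices or fixed edges before then.

Let $P$ be retired at time $\tau$. If $P$ is a path, all its subpaths are called *arcs*. If $P$ is a cycle, its arcs are the subpaths with vertex set $S_\tau\subsetneq V(P)$ for some protected $S$. By (I1), each $R_t$, viewed at time $t+1$, is an arc of its home.

**Lemma 3.5.** *Let $P$ be retired at time $\tau$.*

*(a) Two arcs are disjoint or meet in a subpath. Thus a pair $e$ contained in an arc has a well-defined* span*, the subpath joining its ends inside any such arc.*

*(b) For these pairs, one can compute probability distributions $p_e$ on the edges of their spans such that $\sum_e x_\tau(e)p_e(g)\le1$ for every edge $g$ of $P$.*

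*(c) If $P$ is a cycle, one can sample an* opening edge *of $P$ that lies in each arc $A$ with probability at most $\sigma_\tau(A)$.*

> **Algorithm 2: Assemble.**
>
> 1. Direct every retired path and cycle. Sample an opening edge for each cycle. Deleting this edge gives the *opened* cycle.
> 2. For each guest $Z$, sample a pair $e$ with probability $\mu_Z(e)/|\mu_Z|$. Then sample an edge from $p_e$, using the home of its host. This edge of the host is the *slot* of $Z$.
> 3. Let $H_T$ visit $r$ and then $F_T$, opened if it is a cycle.
> 4. For $t=T-1,\dots,0$, obtain $H_t$ from $H_{t+1}$. First insert each guest of step $t$ immediately after the tail of its slot. Then replace each representative of step $t$ by its opened cycle.
> 5. Return $H=H_0$.

Each $H_t$ is the tour obtained from $H$ by skipping the vertices outside $V_t$. We analyze protected sets and general sets separately.

**Theorem 3.6.** *Conditioned on any outcome of Algorithm 1, every protected set $S$ satisfies $\mathbb E[\operatorname{gap}_H(S)]\le3\sigma(S)$.*

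**Theorem 3.7.** *Every nonempty $S\subseteq V\setminus\{r\}$ satisfies $\mathbb E|\delta_H(S)|\le31000\,x(\delta(S))$.*

Theorem 3.1 follows from these two bounds. A set that is not protected has $\sigma(S)>1/20000$, so its expected number of gaps is at most
$$31000\,(1+\sigma(S))\le31000\cdot20001\,\sigma(S)<10^9\sigma(S).$$

## 4 Approximation Algorithms for Ordering Problems

Given rows $S_1,\dots,S_m$ with rational weights $y_i\ge0$, we solve
$$\mathrm{LP}=\min\Big\{\sum_i y_i\big(\tfrac12x(\delta(S_i))-1\big):\ x\in\mathcal P(V)\Big\}.\tag{3}$$
Every column order gives a feasible point whose value is its weighted number of gaps, so $\mathrm{LP}\le\mathrm{OPT}$. Rounding an optimal point has expected cost at most $10^9\,\mathrm{LP}$. We repeat the rounding until the cost is at most $2\cdot10^9\,\mathrm{LP}$. By Markov's inequality, this takes at most two trials in expectation.

If some rows must have no gaps, we add their equations $x(\delta(S))=2$ to (3). Theorem 3.1 then makes these rows consecutive with probability one.

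**Corollary 4.1.** *The minimum weighted number of gaps has a constant-factor approximation in expected polynomial time. In the unweighted case, the algorithm returns an order with $m+O(q)$ blocks. The same ratio holds, relative to the constrained optimum, when a given family of rows with the consecutive ones property must have no gaps.*

The number $|\delta_H(S)|$ is unchanged when $S$ is complemented. For circular orders, any column can therefore serve as the root.

The same argument applies to points in $\mathbb Q^d$ under the $\ell_1$ metric. This metric is a weighted sum of threshold cuts, one between each two consecutive values of each coordinate. Twice their total weight is $L$, where $L$ is twice the sum of the $d$ side lengths of the bounding box. The length of a tour is thus $L$ plus twice its weighted number of gaps.

**Corollary 4.2.** *The number of gaps in a circular order has a constant-factor approximation. For $\ell_1$ TSP in any dimension, a tour of length $L+O(\mathrm{OPT}-L)$ can be found. Both algorithms run in expected polynomial time.*

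## 5 Discussion and Open Questions

The subtour relaxation determines the minimum number of gaps up to a constant factor, and a single rounding preserves the slack of every cut. The most immediate open question is the best constant in Theorem 3.1, since ours is too large for practical use. A second is whether the rounding can also have expected length $O(\sum_e d_ex_e)$ in an arbitrary metric $d$. Theorem 3.7 gives this for $\ell_1$ metrics. Finally, our objective charges the same amount for every gap. The results do not cover the related problem of minimizing the number of flipped matrix entries.

## A Proofs for the Rounding Algorithm

### A.1 Proof of Lemma 3.2

Let $S_1,S_2,S_3\subseteq V\setminus\{r\}$ have slack at most $\varepsilon/2$. Suppose that all three sets $C_k=(S_i\cap S_j)\setminus S_k$, for $\{i,j,k\}=\{1,2,3\}$, are nonempty. Let $C_0=V\setminus(S_1\cup S_2\cup S_3)$, which contains $r$.

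A pair leaving one of these four disjoint sets crosses at least one $S_i$. A pair joining two of them crosses two of the $S_i$. Therefore
$$8\le\sum_{j=0}^3x(\delta(C_j))\le\sum_{i=1}^3x(\delta(S_i))\le6+3\varepsilon,$$
a contradiction. So every triple intersection equals a pairwise intersection, and induction proves the first claim.

By submodularity, $x(\delta(S_1\cap S_2))\le4+2\varepsilon-x(\delta(S_1\cup S_2))\le2+2\varepsilon$. This proves the second claim. ∎

### A.2 Proof of Lemma 3.3

We omit the index $t$. Invariant (I1) has two consequences that we use repeatedly:

- **(C1)** A covered pair lies in one component of $F$. Hence $w=x$ on pairs between different components.
- **(C2)** If $U$ is an active set or the complement of one, a covered pair inside $U$ is joined by a fixed path inside $U$.

*Checking (a).* Suppose that two bottlenecks divide $Q$ into four nonempty parts. Summing the cut values of these parts gives $8\le2(1.1+1.1)+2+2\varepsilon$, which is false.

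The bottlenecks are therefore pairwise noncrossing, so they correspond to the edges of a tree whose nodes partition $Q$. Three leaves would give three disjoint sides, and then $x(\delta(Q))\ge2.7$. Hence the tree is a path. Its nodes are nonempty because the bottlenecks are distinct and have nonempty sides.

*Checking (b).* We obtain $U$ from $Q$ by removing at most two disjoint sides of bottlenecks. Each removal takes at least $0.9$ from the boundary and adds at most $1.1$. Since $c(\delta(Q))\le2+2\varepsilon$, the first claim follows. The second follows from (1), because $0.8-\varepsilon\ge2/3$.

*Checking (c).* A fixed edge has $w$-weight $1-\varepsilon$. Thus at most one crosses each bottleneck, and at most two leave $Q$.

If $k\ge2$, then $w(B_1,\bar Q)$ and $w(B_k,\bar Q)$ are each at most $1.1+2\varepsilon$. The other cells send at most $0.2+2\varepsilon$ to $\bar Q$ in total. This gives the claims about edges leaving $Q$.

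Suppose that a fixed edge jumps over a cell $B_i$. It is then the only fixed edge across either bottleneck bordering $B_i$, so no fixed edge leaves $B_i$. By (C1),
$$x(\delta(B_i))=w(\delta(B_i))\le2(0.1+\varepsilon)+0.2+2\varepsilon<2,$$
a contradiction.

*Checking (d).* Let an active set $A$ split $Q$. By minimality, $A\not\subseteq Q$. The root lies in neither set, so all four corners $A\cap Q$, $A\setminus Q$, $Q\setminus A$ and $V\setminus(A\cup Q)$ are nonempty.

Call two corners adjacent if their union is $A$, $Q$, or the complement of one of these. We claim that adjacent corners have weight at least $1-\varepsilon$ between them, under both $x$ and $w$. For $x$, this is (1). If no covered pair joins the corners, the same bound holds for $w$. Otherwise (C2) gives a fixed edge between them, which has $w$-weight $1-\varepsilon$.

For $c\in\{x,w\}$, both $A\cap Q$ and $Q\setminus A$ therefore send at least $1-\varepsilon$ to $\bar Q$. Moreover,
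$$c(A\cap Q,\,Q\setminus A)\le c(\delta(A))-c\big(A\setminus Q,\ V\setminus(A\cup Q)\big)\le1+3\varepsilon .$$
So $A\cap Q$ is a side of a bottleneck. ∎

### A.3 Proof of Lemma 3.4

We omit the index $t$ and use primes for time $t+1$.

*Checking (a).* Let $\kappa$ be the $x$-weight of the covered pairs crossing $X$, and let $f$ be the number of fixed edges crossing $X$. Then
$$w(\delta(X))=x(\delta(X))-\kappa+(1-\varepsilon)f.$$
By (2), the first term does not increase.

Every component of $F$ that loses vertices lies in one cell, so $X$ does not split it. By (C1), all covered pairs crossing $X$ survive the step. Their weights do not decrease, again by (2).

A new fixed edge crosses $X$ only if $X\cap Q$ is a side of a bottleneck that no fixed edge crossed before. In that case $f$ increases by exactly one. By (C2), no pair inside $Q$ that crosses $X$ was previously covered. After the step, all pairs inside $R$ are covered. Each cell keeps a vertex, so $X$ splits $R$. Since $x'(\delta(R))\le2+2\varepsilon$, inequality (1) shows that $\kappa$ increases by at least $1-\varepsilon$. This cancels the contribution of the new fixed edge.

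*Checking (b).* Let $B$ be a cell with host $h$ and guest $Z$. Put $W=B\setminus h$ and $\bar B=V\setminus B$. All vertices of $W$ are discarded, and $W$ is a nonempty union of components of $F$.

Two fixed edges leave $B$ from $h$. By (C1) and Lemma 3.3(b),
$$x(W,\bar B)\le w(\delta(B))-2(1-\varepsilon)\le0.4+4\varepsilon\le\tfrac12.$$
Since $x(\delta(W))\ge2$, we get $x(W,h)\ge3/2$. Using (2),
$$x(\delta(h))=x(\delta(B))-x(W,\bar B)+x(W,h)\ge x(\delta(B))+1\ge x'(\delta(h))+1.$$
All degrees equal two under both $x$ and $x'$. Hence $|\mu_Z|=\tfrac12\big(x(\delta(h))-x'(\delta(h))\big)\ge\tfrac12$.

*Checking (c).* A connected set either keeps all its vertices and edges, or shrinks to at most one vertex. So inactive sets remain inactive. Every set active after the step was therefore active before it, and was aligned by Lemma 3.3(d). Part (a) now gives (I2).

The new path $R$ is induced and visits the cells in order, so each aligned set meets it in a prefix or suffix. An earlier path $R_s$ either keeps all its vertices or shrinks to at most one. If it keeps them, it also remains induced. Indeed, $R_s\cap Q$ was connected or empty, so a new edge inside it would create a cycle in $R$. This proves (I1). ∎

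### A.4 Proof of Lemma 3.5

*Checking (a).* This is clear when $P$ is a path. Suppose that two arcs of a cycle have a disconnected intersection. Nonempty intersections of protected sets are protected, so this intersection is active at time $\tau$. Four fixed edges leave it, which contradicts (I2).

*Checking (b).* This is a transportation problem. Pair $e$ has supply $x_\tau(e)$, may use only edges of its span, and each edge has capacity one. By max-flow min-cut, it suffices to show that every collection of pairs has total supply at most the number of edges in the union of its spans.

Each connected component of that union, with vertex set $U$, has at least $|U|-1$ edges. The pairs whose spans lie in it have total supply at most $x_\tau(E(U))\le|U|-1$. Summing over the components proves the condition.

*Checking (c).* Sample a forest on $V(P)$ with marginals given by $x_\tau$. Call an arc *intact* if its vertices induce a connected subgraph of the forest. An arc $A$ induces $|A|-x_\tau(E(A))=1+\sigma_\tau(A)$ components in expectation. So it fails to be intact with probability at most $\sigma_\tau(A)$.

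It remains to show that some edge of $P$ lies in no intact arc, since we can take that edge as the opening edge. Suppose otherwise, and choose a minimal cover of the edges of $P$ by intact arcs.

One arc cannot cover $P$. Two arcs covering $P$ would have a disconnected intersection, contrary to (a). In a minimal cover of a cycle by three arcs, the arcs meet pairwise but have no common vertex. In a minimal cover by four or more, their intersection graph is a chordless cycle. Both configurations are impossible for subtrees of a forest. ∎

### A.5 Proof of Theorem 3.6

We first record two properties of Algorithm 2.

- **(P1)** If $X$ is aligned at step $s$, then $|\delta_{H_s}(X)|=|\delta_{H_{s+1}}(X\setminus D_s)|$. This holds because a guest lies in the same cell as its slot, a retired cycle lies in one cell, and $X$ splits no cell.
- **(P2)** Let $A$ be connected in $F_t$, with home $P$. When $P$ enters the tour, its vertices are consecutive and in their order along $P$. From then until $H_t$ is complete, no vertex of $A$ is replaced and only vertices outside $A$ are added. During this period, two vertices of $A$ that are consecutive in the tour therefore form a directed edge of $P$.

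Fix the outcome of Algorithm 1. Let $t$ be the first time at which $A=S_t$ is inactive. The set $A$ is nonempty, because active sets are aligned and every cell keeps a vertex. By Lemma 3.3(d) and (P1), $\operatorname{gap}_H(S)=\operatorname{gap}_{H_t}(A)$.

Let $P$ be the home of $A$, retired at time $\tau\ge t$. Then $A$ is an arc of $P$, or $P$ is a cycle and $A$ is all of it.

*Gaps from opening a cycle.* When $P$ enters the tour, $A$ has at most one gap. It has one only if it is an arc containing the opening edge. By Lemma 3.5(c), this has probability at most $\sigma_\tau(A)\le\sigma(S)$.

*Gaps from guests.* Afterwards, inserting a guest creates a gap only if the tail of its slot and the current successor of that tail both lie in $A$. By (P2), the slot is then an edge of $A$. Each such guest creates one gap. Let $\mathcal Z$ be the set of guests from steps $t,\dots,\tau-1$ whose hosts have home $P$.

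Hosts in a single step are disjoint. Thus every pair $e\subseteq V(P)$ satisfies
$$\sum_{Z\in\mathcal Z}\mu_Z(e)\le x_\tau(e)-x_t(e).\tag{4}$$

Suppose that $A$ is an arc, and let $p_e(A)$ be the total probability that $p_e$ gives to its edges. By Lemma 3.4(b) and (4), the expected number of slots in $A$ is at most
$$2\sum_e\big(x_\tau(e)-x_t(e)\big)p_e(A)\ \le\ 2\big(|A|-1-x_t(E(A))\big)=2\sigma_t(A).$$
The inequality uses Lemma 3.5(b) on the $|A|-1$ edges of $A$, and the fact that $p_e(A)=1$ for $e\subseteq A$.

If $A$ is the whole cycle, then Lemma 3.4(b) and (4) give directly
$$|\mathcal Z|\le2\big(x_\tau(E(A))-x_t(E(A))\big)\le2\sigma_t(A).$$

Since $\sigma_t(A)\le\sigma(S)$, the two sources together contribute at most $3\sigma(S)$ gaps in expectation. ∎

### A.6 Proof of Theorem 3.7

We follow a set $X_t\subseteq V_t\setminus\{r\}$ through Algorithm 1, starting from $X_0=S$. Whenever it is not aligned, we modify it and charge the change to the potential
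$$\Phi_t(X)=x_t(\delta(X))+\tfrac1{50}\,w_t(\delta(X)).$$
Write $n_t=|\delta_{H_t}(X_t)|$.

If $X_t$ is aligned, set $X_{t+1}=X_t\setminus D_t$. Then $n_t=n_{t+1}$ by (P1). The potential does not increase, by (2) and Lemma 3.4(a).

Otherwise, $X_t$ splits $Q$ into two sides $Y,Y'$ that do not form a bottleneck. Put
$$a=x_t(Y,Y'),\qquad b=w_t(Y,Y').$$
By (1), $a\ge1-\varepsilon$. Also $b\ge1-\varepsilon$, because either a fixed edge joins the sides or (C2) gives $b=a$.

*The potential drops by at least $(a+b)/1500$.* Let $\tilde X=X_t\triangle Y$, for a side $Y$ chosen below. This set contains $Q$ or avoids it, so it is aligned. For any nonnegative vector $c$,
$$c(\delta(X_t))-c(\delta(\tilde X))\ge c(Y,Y')-c(Y,\bar Q).$$

If $a>1.1$, choose $Y$ with $x_t(Y,\bar Q)\le1+\varepsilon$. The drop in $\Phi_t$ is at least
$$a-1-\varepsilon+\frac{b-2-2\varepsilon}{50}\ \ge\ a-1.045+\frac b{50}\ \ge\ \frac a{20}+\frac b{50}.$$

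If $a\le1.1$, each side sends $x_t$-weight at least $2-a\ge0.9$ to $\bar Q$. Consequently each side sends at most $a+2\varepsilon$. The bottleneck conditions hold for $x_t$, so one of them fails for $w_t$.

Choose the side $Y$ that minimizes $\omega=w_t(Y,\bar Q)$. By (I2), $\omega\le1+\varepsilon$. Either $b>1.1$ or $\omega<0.9$, and in both cases $\omega\le0.91b$. The drop is at least
$$\frac{0.09\,b}{50}-2\varepsilon\ \ge\ 0.0015\,b\ \ge\ \frac{a+b}{1500}.$$

In both cases, set $X_{t+1}=\tilde X\setminus D_t$. Since $\tilde X$ is aligned,
$$\Phi_t(X_t)-\Phi_{t+1}(X_{t+1})\ge(a+b)/1500.\tag{5}$$

*The expected value of $n_t-n_{t+1}$ is at most $20(a+b)$.* Condition on the history before step $t$. We pass from $(H_{t+1},X_{t+1})$ to $(H_t,X_t)$ in three moves.

1. Restore the membership of the vertices of $R_t$ to agree with $X_t$. By (P2), every edge of $H_{t+1}$ inside $R_t$ is an edge of the path $R_t$. The number of crossings therefore grows by at most $|\delta_{H_{t+1}}(R_t)|$ plus the number of edges of $R_t$ that cross $X_t$.
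2. Insert the guests. A guest adds no crossings if $X_t$ does not split its cell. Otherwise it adds at most two plus the number of its own edges that cross $X_t$.
3. Expand the representatives. A cycle that is not split adds no crossings. A split cycle has $j\ge2$ crossing edges and adds at most $j+2\le2j$.

We next count the new edges in $R_t$ and in the guests that cross $X_t$. Let $\nu$ be the number of cells split by $X_t$. Let $\lambda$ be the number of new crossing edges between cells.

In a split cell $B_i$, membership in $X_t$ changes at most $2|T_i\cap\delta(X_t)|$ times along the preorder. Passing to the starts of the pieces does not increase this count. Moving two pieces to the front and back adds at most two. Each new edge leaves the end of a piece rather than its start, which adds at most the number of old crossing edges in the pieces of $B_i$.

Let $f$ be the number of edges of $F_t$ inside $Q$ that cross $X_t$. Each is counted at most twice above. Hence
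$$n_t-n_{t+1}\le 2f+2\sum_i|T_i\cap\delta(X_t)|+4\nu+\lambda+|\delta_{H_{t+1}}(R_t)|.$$
The terms are bounded as follows.

| Quantity | Bound | Reason |
|---|---|---|
| $f$ | $b/(1-\varepsilon)$ | Each fixed edge has $w_t$-weight $1-\varepsilon$. |
| $\mathbb E\sum_i\lvert T_i\cap\delta(X_t)\rvert$ | $3a$ | The tree marginals are at most $3x_t$. |
| $\nu$ | $3a/2$ | Each split cell contains crossing weight at least $2/3$, by Lemma 3.3(b). |
| $\lambda$ | $3a$ | The same holds for each split union $B_i\cup B_{i+1}$, and a pair lies in at most two such unions. |
| $\mathbb E\lvert\delta_{H_{t+1}}(R_t)\rvert$ | $2+6\varepsilon$ | $R_t$ is the part of a protected set in $V_{t+1}$. Apply Theorem 3.6, noting that skipping vertices adds no crossings. |

Since $a\ge1-\varepsilon$, the conditional expectation of $n_t-n_{t+1}$ is at most
$$\frac{2b}{1-\varepsilon}+15a+3\le20(a+b).$$

*Summing over the steps.* Together with (5), this shows that every step satisfies
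$$\mathbb E[n_t-n_{t+1}]\le30000\ \mathbb E\big[\Phi_t(X_t)-\Phi_{t+1}(X_{t+1})\big].$$
All edges of $H_T$ other than the two at $r$ are fixed, so $n_T\le51\,\Phi_T(X_T)+2$. Since $w_0=x$ and $x(\delta(S))\ge2$, telescoping gives
$$\mathbb E|\delta_H(S)|\le30000\,\Phi_0(S)+2=30600\,x(\delta(S))+2\le31000\,x(\delta(S)).\qquad∎$$
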